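# Non-displaceable Lagrangian tori in $S^2\times S^2$ and $\mathbb{CP}^2$ from $p$-adic critical points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fukaya, Oh, Ohta and Ono used one toric degeneration to find a continuous family of non-displaceable Lagrangian tori in the monotone $S^2\times S^2$. We determine exactly which torus fibres are non-displaceable for every toric degeneration of $S^2\times S^2$ or $\mathbb{CP}^2$ obtained by mutation. This gives infinitely many inequivalent continuous families of non-displaceable tori in both manifolds, and proves a conjecture of Tonkonog and Vianna. The method is to sum disc counts $p$-adically.

## 1. Introduction

### Previous results

Fukaya–Oh–Ohta–Ono [FOOO1] degenerate the monotone $S^2\times S^2$ to $\mathbb P(1,1,2)$. They show that the tori over the segment from the monotone point to the singular vertex are non-displaceable. They later proved that these tori are superheavy [FOOO2], and Lou [L] classified the other fibres of this degeneration. Related results give non-displaceable tori in $(\mathbb{CP}^1)^{2m}$ [V3] and near chains of Lagrangian spheres [Su], and non-displaceable links in non-monotone $S^2\times S^2$ [MS].

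Vianna [V1, V2] used the other toric degenerations to construct infinitely many monotone tori. He asked which of his diagrams have a continuum of non-displaceable fibres [V2, §6.4]. Brendel–Hauber–Schmitz [BHS] distinguished infinitely many families of non-monotone tori near the singular vertices, without deciding their displaceability.

Tonkonog and Vianna [TV, Conjecture 1.1] conjectured that the analogues $T_a\subset\mathbb{CP}^2$, $0<a\le1/3$, of the tori of [FOOO1] are non-displaceable. They showed that $T_a$ cannot be displaced from the Clifford torus when $a\le 1/9$. They also showed that bulk deformations by degree-two classes cannot prove the conjecture. It is listed as open in [LZ] (August 2026).

To my knowledge, the tori of [FOOO1] were the only non-monotone tori in the monotone $S^2\times S^2$ known to be non-displaceable, and no such torus was known in $\mathbb{CP}^2$.

### New results

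Let $X$ be $S^2\times S^2$ or $\mathbb{CP}^2$, with $[\omega]=c_1(X)$. Its moment polygon $\Delta_0$ is the square with vertices $(\pm1,\pm1)$, or the triangle with vertices $(-1,-1),(2,-1),(-1,2)$. Call these vertices $e_1,\dots,e_r$.

Write $[a]_+=\max(a,0)$. The *mutation at $k$* of the data $(\Delta;e_1,\dots,e_r)$ is
$$\tau_k(u)=u+[\det(e_k,u)]_+e_k,\qquad \Delta'=\tau_k(\Delta),\qquad e_k'=-e_k,\qquad e_j'=\tau_k(e_j)\quad(j\ne k).$$
A *mutated polygon* is a polygon obtained from $\Delta_0$ by finitely many mutations. These are moment polygons of toric degenerations of $X$.

- For $S^2\times S^2$ they include the triangles of all $\mathbb P(a^2,b^2,2c^2)$ with $a^2+b^2+2c^2=4abc$, as well as quadrilaterals.
- For $\mathbb{CP}^2$ they are the triangles of $\mathbb P(a^2,b^2,c^2)$ with $a^2+b^2+c^2=3abc$.

The *index* of a vertex is the absolute value of the determinant of the primitive normals to its two edges. A vertex is *singular* if its index exceeds $1$. Each mutated polygon gives pairwise disjoint Lagrangian tori $T_\Delta(u)\subset X$, $u\in\operatorname{Int}\Delta$, of which only $T_\Delta(0)$ is monotone (see §2).

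**Theorem A.** *Let $\Delta$ and $\Delta'$ be mutated polygons for $X$.*

1. *$T_\Delta(u)$ is non-displaceable if and only if $u=0$, or $u=tv$ with $v$ a singular vertex and $0<t<1$.*
2. *Let $v,v'$ be vertices and $0<t,t'<1$. If a symplectomorphism of $X$ takes $T_\Delta(tv)$ to $T_{\Delta'}(t'v')$, then $t=t'$ and the corners at $v$ and $v'$ are $GL_2(\mathbb Z)$-equivalent.*
3. *Each non-displaceable $L=T_\Delta(u)$ is superheavy for a symplectic quasi-state $\zeta$ induced by a Calabi quasimorphism. That is, $\min_LH\le\zeta(H)\le\max_LH$ for all $H$.*

**Corollary B.** *Let $N>1$ be one of $a^2,b^2,2c^2$ for a positive integer solution of $a^2+b^2+2c^2=4abc$, for example $N=2,\ 3^2,\ 11^2,\ 41^2,\dots$. Then $S^2\times S^2$ contains a family $T_N(t)$, $0\le t<1$, of pairwise disjoint non-displaceable tori. Only $T_N(0)$ is monotone, and it is not equivalent to the product of equators. No two of the tori $T_N(t)$ with $t>0$ are related by a symplectomorphism.*

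The family of [FOOO1] is the case $N=2$. Families can also share an endpoint: for $\mathbb P(9,121,2)$ the non-displaceable fibres lie over a tripod.

**Corollary C.** *The Tonkonog–Vianna conjecture holds. Moreover:*

- *No $T_a$ with $a\le1/3$ can be displaced from the Clifford torus.*
- *$\mathrm{Ham}(\mathbb{CP}^2)$ has a continuum of linearly independent Calabi quasimorphisms.*
- *With Hofer's metric, $\mathrm{Ham}(\mathbb{CP}^2)$ contains an isometric copy of $C_c^\infty(0,1)$ with the norm $\max-\min$.*

### The idea

In the coordinates of [FOOO1], the monotone torus has potential
$$y_1+y_2+y_1^{-1}y_2^{-2}+2y_2^{-1},$$
with critical point $(1/2,2)$. The $2$-adic valuation of this point is $(-1,1)$, which is the direction of the non-displaceable segment.

For $\mathbb P(1,1,4)$ the potential is $y_1+y_2+y_1^{-1}y_2^{-4}+2y_2^{-2}$. Its critical point $(1/4,2)$ has $2$-adic valuation $(-2,1)$, the direction of the tori $T_a$. The cancellation modulo $8$ observed in [TV] is the leading-order part of this critical point equation.

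In §3 we show that a $p$-adic critical point makes the whole corresponding segment non-displaceable. In §4 we find a suitable prime for every singular vertex. We use the classical transversality, compactness, gluing and orientation theory for holomorphic curves, as in [BC] and [FOOO3, Ch. 8]. No virtual techniques are needed.

## 2. Background

Let $M=\mathbb Z^2$ be the lattice dual to the one containing the $e_j$. Put $\|u\|_\Delta=\inf\{s>0:u\in s\Delta\}$. We use the following known facts.

**(A1)** [Sy, V1, V2, E] A mutated polygon $\Delta$ is convex, and is the base diagram of an almost toric fibration of $X$ with $r$ nodes and monotone fibre over $0$. Node $j$ lies on the ray $\mathbb R_{>0}e_j$, and its cut runs outward along that ray. The vertices of $\Delta$ are the points where these rays meet $\partial\Delta$. If a vertex is $e_j/n$ and its ray carries $d$ nodes, its index is $dn^2$. Each edge lies on a line $\langle m,u\rangle=-1$ with $m\in M$ primitive. Mutation slides a node through the origin and reverses its cut.

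**(A2)** [Sy], [E, Ch. 8], [BHS, §2] The diagram determines $X$, together with the regular fibre over a given point, up to symplectomorphism. A nodal trade or slide changes the fibration only over an arbitrarily small neighbourhood of the vertex or segment involved.

Slide the nodes towards the vertices in countably many steps. In the limit, an open subset of $X$ fibres over $\operatorname{Int}\Delta$ without singular fibres, and so is symplectomorphic to $\operatorname{Int}\Delta\times T^2$. Its fibres are the tori $T_\Delta(u)$. We have $H_1(T_\Delta(u))=M$. With $\mu$ the Maslov index,
$$\omega(\beta)=\tfrac12\mu(\beta)+\langle\partial\beta,u\rangle\qquad\text{for }\beta\in H_2(X,T_\Delta(u)).\tag{1}$$

The *potential* $W=\sum c_my^m\in\mathbb Z[M]$ of a monotone torus counts Maslov index $2$ discs through a generic point according to their boundary class $m$. We use the standard spin structure. Let $W_\Delta$ be the potential of $T_\Delta(0)$.

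**(A3)** By [CO], $W_{\Delta_0}=\sum y^m$, summed over the primitive inward normals of $\Delta_0$. By the wall-crossing formula [PT, Theorem 1.2 and §4], mutation at $k$ gives $W_{\Delta'}\circ\psi_k=W_\Delta$, where
$$\psi_k(y)^m=y^m(1+z_k^{-1})^{-\langle m,e_k\rangle},\qquad z_k=y^{\det(e_k,\,\cdot\,)}.$$

**(A4)** For $u$ in an open dense subset of $\Delta_0$, the standard toric fibre over $u$ has displacement energy $1-\|u\|_{\Delta_0}$. See [CS], and also [LZ, §2].

## 3. A $p$-adic criterion for non-displaceability

**Theorem D.** *Let $X$ be any closed symplectic four-manifold. Let $U\subset\mathbb R^2$ be a convex open neighbourhood of $0$, and let $U\times T^2\subset X$ be symplectically embedded, with fibres $L_u$ satisfying (1). Suppose that the potential $W$ of $L_0$ has a critical point $y\in(\mathbb Q_p^\times)^2$. If $\lambda>0$ and $u=\lambda\operatorname{val}_p(y)\in U$, then $L_u$ is non-displaceable.*

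The proof combines Fukaya's trick [F2] with Gromov's displacement argument [G], in the form given in [F1]. The use of non-unitary weights $y^m$ goes back to Cho [C].

Put $L=L_u$ and $\nu=\lambda\operatorname{val}_p$. Then
$$\nu(y^m)=\langle m,u\rangle.\tag{2}$$

### Step 1: the almost complex structure

We construct an $\omega$-tame $J$ and a point $q\in L$ with two properties.

- **(a)** Non-constant $J$-discs on $L$ have $\mu\ge2$, and non-constant $J$-spheres have $c_1\ge1$.
- **(b)** The Maslov $2$ discs $w$ through $q$ are regular and finite in number. With their signs $\epsilon_w$, they compute the Laurent polynomial $W$.

For $u=0$ this is standard. Otherwise choose real linear coordinates in which $u=\partial_{x_1}$ and $\omega=\sum dx_i\wedge d\theta_i$. Take $\chi\in C_c^\infty(U)$ equal to $1$ on the segment $[0,u]$, and let $\phi$ be the time-one flow of $\chi\,\partial_{x_1}$. Then $\phi(L_0)=L$, and
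$$\phi(x,\theta)=(F(x),x_2,\theta),\qquad F_1>0,$$
where $F_i=\partial F/\partial x_i$.

Near $\operatorname{supp}\chi\times T^2$ put $J_0\partial_{x_1}=\delta\partial_{\theta_1}$ and $J_0\partial_{x_2}=\partial_{\theta_2}$. Extend $J_0$ to an $\omega$-compatible structure on $X$. For $\xi=a_1\partial_{x_1}+a_2\partial_{x_2}+\delta b_1\partial_{\theta_1}+b_2\partial_{\theta_2}$ we have
$$\phi^*\omega(\xi,J_0\xi)=\delta F_1(a_1^2+b_1^2)+\delta F_2(a_1a_2+b_1b_2)+a_2^2+b_2^2.$$
This is positive definite once $\delta F_2^2<4F_1$. So for small $\delta>0$, the form $\phi^*\omega$ tames $J_0$.

Taming is an open condition, so we may perturb $J_0$ to a generic $\omega$-compatible structure that is still tamed by $\phi^*\omega$. Then $J=\phi_*J_0$ is $\omega$-tame. Its discs on $L$ are the images of the $J_0$-discs on the monotone torus $L_0$. This gives (a) and (b).

Regard the boundaries $\partial w$ as loops, and form the $1$-cycle
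$$\Gamma=\sum_w\epsilon_w\,y^{\partial w}\,\partial w .$$
Since $y$ is a critical point of $W$,
$$[\Gamma]=\sum_mc_my^m\,m=0\quad\text{in }H_1(L;\mathbb Q_p).\tag{3}$$

### Step 2: the moduli spaces

Suppose that a Hamiltonian $H$ displaces $L$. Identify the disc minus $\{\pm1\}$ with $\mathbb R\times[0,1]$. Choose compactly supported cutoffs $\rho_R:\mathbb R\to[0,1]$, $R\ge0$, which first increase and then decrease. We require $\rho_0=0$, and $\rho_R=1$ on $[-R,R]$ for $R\ge1$.

Let $\mathcal N(k,m)$ be the space of pairs $(R,f)$, where $f:(D^2,\partial D^2)\to(X,L)$ has Maslov index $k$ and boundary class $m$, and
$$\partial_sf+J\big(\partial_tf-X_{G_{R,s,t}}(f)\big)=0.$$
Here $G$ is $\rho_R(s)H_t$ plus a uniformly small generic perturbation. The perturbation is supported in a fixed compact subset of the open strip and vanishes at $R=0$.

The space $\mathcal N(k,m)$ is an oriented manifold of dimension $k+3$. By (a), the only solutions with $R=0$ and $k\le0$ are the constants, which are regular. We may assume that $\mathrm{ev}(R,f)=f(1)$ is transverse to $q$ and to the loops $\partial w$. In particular, $\mathrm{ev}$ misses $q$ when $k=-2$.

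By (1), a solution has energy at most $k/2+\langle m,u\rangle+C$, with $C$ independent of $R,k,m$. Since $H$ has no chord from $L$ to $L$, each slice $\{s\}\times[0,1]$ on which $G=H$ contributes a definite amount to the energy. An energy bound therefore bounds $R$. Gromov compactness now shows that, for given $k$ and $C'$, only finitely many $m$ with $\langle m,u\rangle\le C'$ have $\mathcal N(k,m)\neq\emptyset$. Together with (2), this gives
$$y^m\to0\ \text{ in }\mathbb Q_p\quad\text{as $m$ runs over the classes with }\mathcal N(k,m)\ne\emptyset.\tag{4}$$

### Step 3: counting ends

By (a), each bubble lowers the Maslov index of the principal component by at least $2$. The spaces with $k\le-4$ are empty. Hence $\mathcal N(-2,m)$ is a closed oriented $1$-manifold. Put
$$\gamma_m=\mathrm{ev}_*[\mathcal N(-2,m)]\in H_1(L;\mathbb Z).$$

Now consider the $1$-manifold $\mathrm{ev}^{-1}(q)\subset\mathcal N(0,m)$. Its boundary at $R=0$ is one constant map if $m=0$, and is empty otherwise.

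A limit with bubbling has a principal component of Maslov index $-2$ and exactly one non-constant bubble. The principal component does not send $1$ to $q$. So the marked point must lie on the bubble. The bubble is therefore one of the discs $w$, attached at the point $1$.

Such configurations are the transverse intersections of $\mathrm{ev}|_{\mathcal N(-2,m-\partial w)}$ with the loop $\partial w$. By gluing, each is the limit of exactly one end. The sign of that end is the intersection sign, times $\epsilon_w$, times a universal sign. Thus, for a fixed $\kappa=\pm1$,
$$\delta_{m,0}=\kappa\sum_w\epsilon_w\;\gamma_{m-\partial w}\cdot[\partial w].$$

Multiply by $y^m$ and sum over $m$. The $\gamma_m$ are integral classes, so the sums converge by (4). Using (3),
$$1=\kappa\Big(\sum_my^m\gamma_m\Big)\cdot[\Gamma]=0 .$$
This contradiction proves Theorem D. ∎

## 4. A prime for every singular vertex

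Fix a sequence of mutations leading to $\Delta$. Nodes on a common ray have the same vector $e_j$, so the resulting polygon does not depend on which of them is mutated. We always mutate the innermost one, which then becomes the innermost node on the opposite ray.

Put $b_{ij}=\det(e_i,e_j)$. Attach positive numbers $x_j$ to the nodes, all equal to $1$ for $\Delta_0$. Mutation at $k$ changes only $x_k$, by the rule
$$x_kx_k'=S_k:=A_k+B_k,\qquad A_k=\prod_jx_j^{[b_{kj}]_+},\quad B_k=\prod_jx_j^{[-b_{kj}]_+}.\tag{5}$$
Define $y\in(\mathbb Q_{>0})^2$ by $y^m=\prod_jx_j^{\langle m,e_j\rangle}$. Then
$$z_k=A_k/B_k,\qquad \operatorname{val}_p(y)=\sum_j\operatorname{val}_p(x_j)\,e_j.\tag{6}$$

**Lemma 4.1.** *The point $y$ is a critical point of $W_\Delta$.*

*Proof.* For $\Delta_0$ we have $y=(1,1)$, and the normals sum to zero. Under mutation,
$$y'^{\,m}=y^m\big(A_k/(x_kx_k')\big)^{\langle m,e_k\rangle}=\psi_k(y)^m.$$
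Since $\psi_k$ is a diffeomorphism of $(\mathbb R_{>0})^2$, the claim follows from (A3). ∎

**Lemma 4.2.** *The vertices of the Newton polygon of $W_\Delta$ are the primitive inward normals of $\Delta$, and their coefficients are $1$.*

*Proof.* For $u$ of irrational slope, let $\operatorname{ord}_u$ be the monomial valuation on rational functions with $\operatorname{ord}_u y^m=\langle m,u\rangle$. The function $\psi_k^*y^m$ has order $\langle m,\tau_ku\rangle$ and leading coefficient $1$. These orders are distinct for distinct $m$. By induction, $W_\Delta$ has order $-\|u\|_\Delta$ and leading coefficient $1$ for every such $u$. Now use the description of the edges in (A1). ∎

The matrix $(b_{ij})$ mutates by the Fomin–Zelevinsky rule, and (5) is the exchange relation; compare [GHK]. So $x_j$ is the value at $(1,\dots,1)$ of a cluster variable $X_j$ in a skew-symmetric cluster algebra. We use two theorems about such algebras.

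**(C1)** [FZ, LS] Each cluster variable is a Laurent polynomial with non-negative integer coefficients in any cluster.

**(C2)** [CL] The seeds whose clusters contain a given set of cluster variables form a connected subgraph of the exchange graph.

By (C1), the $x_j$ are positive integers.

**Lemma 4.3.** *If $x_j=1$, then $X_j$ belongs to the initial cluster.*

*Proof.* By (C1), $X_j$ is a Laurent monomial $\prod Z_i^{a_i}$ in the initial variables $Z_i$. It remains a Laurent polynomial after the substitution $Z_i=(\text{binomial})/Z_i'$, so $a_i\ge0$.

Each $Z_i$ with $a_i>0$ is then a unit in the Laurent ring of $X_1,\dots,X_r$. It is therefore a monomial in these variables, with non-negative exponents by the same argument. Comparing degrees gives $X_j=Z_i$ for some $i$. ∎

**Lemma 4.4.** *The following hold at every stage.*

1. *If $e_i\ne e_j$, then $x_i$ and $x_j$ are coprime.*
2. *If $e_i=e_l$, node $l$ is nearer the origin than node $i$, and a prime $p$ divides $x_i$, then $\operatorname{val}_p(x_l)=\operatorname{val}_p(S_l)$.*

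*Proof.* Both statements hold initially. Assume them, and mutate at $k$.

*Statement 1.* Since $\tau_k$ is injective, only pairs involving $k$ need checking. Suppose that $p$ divides $x_k'$ and $x_j$, where $e_j'\ne e_k'$.

If $b_{kj}\ne0$, then $p$ divides $S_k$ and one of $A_k,B_k$, hence both. So $p$ divides the numbers of two nodes on opposite sides of the line $\mathbb Re_k$. This contradicts statement 1 before the mutation.

If $b_{kj}=0$, then $e_j=e_k$. Since $k$ was innermost, statement 2 gives $\operatorname{val}_p(x_k')=\operatorname{val}_p(S_k)-\operatorname{val}_p(x_k)=0$. This is again a contradiction.

*Statement 2 for nodes on the line $\mathbb Re_k$.* All these nodes have $S_l=S_k$, and the mutation does not change this number. The only new pairs are $(i,k)$ with $e_i=-e_k$. If $p\mid x_i$, then $p\nmid x_k$ by statement 1. Hence $\operatorname{val}_p(x_k')=\operatorname{val}_p(S_k)$.

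*Statement 2 for a pair $(i,l)$ off that line.* Let $p\mid x_i$. By statement 1, both before and after the mutation, $p$ divides only numbers on the ray of $l$. Thus $z_l$ is a $p$-adic unit, and
$$\operatorname{val}_p(S_l)=\operatorname{val}_p(1+z_l),\qquad \operatorname{val}_p(S_l')=\operatorname{val}_p(1+z_l').$$
Put $b=b_{kl}\neq0$ and $\sigma=\operatorname{sign}b$. The formulas for $\psi_k$ and $e_l'$ give $z_l'=z_l(1+z_k^\sigma)^b$. Moreover,
$$\operatorname{val}_p(z_k^\sigma)=|b|\sum_{e_j=e_l}\operatorname{val}_p(x_j)>\operatorname{val}_p(x_l)=\operatorname{val}_p(1+z_l).$$
So $z_l'-z_l$ has larger valuation than $1+z_l$. Therefore $\operatorname{val}_p(S_l')=\operatorname{val}_p(S_l)=\operatorname{val}_p(x_l)$. ∎

**Proposition 4.5.** *Let $v$ be a vertex of $\Delta$.*

1. *If $v$ is singular, there is a prime $p$ with $\operatorname{val}_p(y)\in\mathbb R_{>0}\,v$.*
2. *If $v$ is not singular, then up to $GL_2(\mathbb Z)$ the diagram can be reached from $\Delta_0$ by mutations that never move the unique node on the ray of $v$.*

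*Proof.* We distinguish two cases.

**Case 1: some node $j$ on the ray of $v$ has $x_j>1$.** Take a prime $p\mid x_j$. By Lemma 4.4 and (6), $\operatorname{val}_p(y)\in\mathbb R_{>0}v$.

We claim that $v$ is singular. Otherwise the inward normals $m_1,m_2$ at $v$ form a basis of $M$. By Lemma 4.2, the terms of $W_\Delta(y)$ of least valuation are exactly $y^{m_1}$ and $y^{m_2}$. The $m_1$-component of the equation $\sum c_my^mm=0$ then reads
$$y^{m_1}+(\text{terms of larger valuation})=0,$$
which is impossible.

**Case 2: $x_j=1$ for all nodes on the ray of $v$.** By Lemma 4.3 the corresponding $X_j$ are initial variables. By (C2), the same cluster can be reached from the initial one by a sequence that mutates none of them.

The cluster determines the diagram up to $GL_2(\mathbb Z)$. To see this, put $Y^m=\prod_j X_j^{\langle m,e_j\rangle}$. As in Lemma 4.1, $Y'=\psi_k(Y)$. So the field $\mathbb Q(Y)$ and its element $W_\Delta(Y)$ are independent of the mutation sequence. The $Y^m$ are exactly the Laurent monomials in the cluster that lie in this field. The cluster therefore determines the lattice $M$, the functionals $e_j$ and the polynomial $W_\Delta$. By Lemma 4.2 it determines $\Delta$.

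We may thus use the new sequence. Along it, the vectors $e_j$ in question are only transformed by the bijections $\tau_k$. They start as distinct points of $\partial\Delta_0$, so they end as distinct points of $\partial\Delta$. Hence there is only one of them, and $v=e_j$. By (A1), $v$ has index $1$.

So singular vertices fall under Case 1 and the others under Case 2. This proves both statements. ∎

**Example.** Mutate the square at $(1,1)$ and then at $(1,-1)$. The result has vertices $(5,-1)$, $(-1,-1)$, $(-\frac13,\frac13)$, of indices $1,2,9$. With $g=1+(y_1y_2)^{-1}$,
$$W_\Delta=y_1^2y_2^{-1}g^3+2y_1g+y_2,\qquad y=\left(\tfrac1{10},\tfrac52\right).$$
The valuations $\operatorname{val}_2(y)=(-1,-1)$ and $\operatorname{val}_5(y)=(-1,1)$ point to the two singular vertices.

## 5. Proof of Theorem A(1), A(2) and Corollary B

**Non-displaceability.** Let $u=tv$ with $v$ singular and $0<t<1$. Proposition 4.5 gives a prime $p$ and a number $\lambda>0$ with $u=\lambda\operatorname{val}_p(y)$. For $u=0$, take a prime dividing none of the $x_j$. In both cases Theorem D applies, by Lemma 4.1.

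**Displaceability.** Let $u\neq0$ lie on no ray through a singular vertex. If $u$ lies on the ray of a non-singular vertex, use the sequence from Proposition 4.5(2), and leave the node of that vertex where it is.

Slide all the other nodes into $\varepsilon\Delta$, where $\varepsilon<\|u\|_\Delta$. None of them crosses $u$. Then undo the mutations one at a time, by slides inside this small region. By (A2), these operations do not affect our torus. It is now the fibre over a point $u_0$ of a diagram with polygon $\Delta_0$. Here $u_0$ is the preimage of $u$ under the composite of the maps $\tau_k$, so $\|u_0\|_{\Delta_0}=\|u\|_\Delta$.

Slide each node that is not on the ray of $u_0$ out to its vertex, and undo its nodal trade. Let $\Phi:X\to\Delta_0$ be the standard moment map. If no node remains, our torus is $\Phi^{-1}(u_0)$. Otherwise the fibration differs from $\Phi$ by one nodal trade and a slide that stops before the origin.

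In both cases the torus lies in $\Phi^{-1}(V)$, where $V$ is an arbitrarily thin neighbourhood of a compact segment of the open ray $\mathbb R_{>0}u_0$. This set is displaceable:

- On $S^2\times S^2$, rotating both spheres by $\pi$ about a horizontal axis covers the map $u\mapsto-u$.
- On $\mathbb{CP}^2$, the cyclic permutation of coordinates covers a linear map of order three.

Both are Hamiltonian diffeomorphisms, and both linear maps displace $V$. This proves A(1).

**Inequivalence.** We use displacement energy germs, following [CS, BHS]. By the argument just given and (A4), $T_\Delta(u)$ has displacement energy $1-\|u\|_\Delta$ for $u$ in an open dense set.

Suppose that a symplectomorphism takes $T_\Delta(tv)$ to $T_{\Delta'}(t'v')$. It induces some $A\in GL_2(\mathbb Z)$ on $H^1$. By Weinstein's neighbourhood theorem, for small $\xi$ the image of $T_\Delta(tv+\xi)$ is Hamiltonian isotopic to $T_{\Delta'}(t'v'+A\xi)$. Hence
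$$\|tv+\xi\|_\Delta=\|t'v'+A\xi\|_{\Delta'}$$
for a dense set of small $\xi$, and by continuity for all small $\xi$. Taking $\xi=0$ gives $t=t'$. Comparing the sets where the two sides are at most $t$ shows that $A$ identifies the two corners. This proves A(2). ∎

**Proof of Corollary B.** Choose a triangle $\Delta$ with a vertex $v$ of index $N$, and put $T_N(t)=T_\Delta(tv)$. By Lemma 4.2, the potential distinguishes $T_N(0)$ from the product of equators. The other claims follow from (1), A(1) and A(2). ∎

## 6. Superheaviness

Let $L=T_\Delta(u)$ be non-displaceable. Choose $p$ and $\lambda$ as in §5, and keep the notation $\nu,y,J,q,\Gamma$ of §3. We adapt the construction of Entov and Polterovich [EP1, EP2] by including $\nu$ in the action filtration. The dependence of ordinary spectral invariants on the coefficients is studied in [KS].

### Spectral invariants

For non-degenerate $H$, let $CF_*(H)$ be the Floer complex of capped orbits over $\mathbb Q_p$, graded so that the unit $[X]$ has degree $4$. By monotonicity it is finite-dimensional in each degree. With $\mathcal A_H(x)=\int H(t,x(t))\,dt-\int_{\rm cap}\omega$, define
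$$\ell\Big(\sum a_xx\Big)=\max_x\big(\mathcal A_H(x)-\nu(a_x)\big),\qquad c(a,H)=\inf\{\ell(\xi):[\xi]=\mathrm{PSS}(a)\}.$$
In each degree the boundaries form a closed subspace and $\ell$ takes a discrete set of values. So for homogeneous $a\neq0$, the number $c(a,H)$ is finite and lies in the countable set $\operatorname{Spec}(H)+\lambda\mathbb Z$.

The differential, continuation maps, pair-of-pants product and naturality isomorphisms have integer coefficients, and $\nu\ge0$ on $\mathbb Z$. Their usual action estimates therefore hold for $\ell$. Consequently $c$ has the usual monotonicity, shift, Lipschitz, triangle and invariance properties, and it extends to all $H$.

For $\mathbb{CP}^2$ let $e=[X]$. For $S^2\times S^2$ let $e$ be one of the idempotents $e_\pm=([X]\pm P)/2$, where $P$ is the point class shifted to degree $4$, so that $P*P=[X]$. In each case $e*QH_4=\mathbb Q_p\,e$.

Let $\bar H$ generate the inverse flow. We claim that
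$$c(e,H)+c(e,\bar H)\le C,\tag{7}$$
with $C$ independent of $H$.

With the norms $\exp\ell$, the dual of $CF_4(H)$ is $CF_0(\bar H)$. The Hahn–Banach theorem holds over $\mathbb Q_p$. It gives a functional of norm $\exp(-c(e,H))$ that vanishes on boundaries and equals $1$ on $\mathrm{PSS}(e)$. This functional represents a class $b\in QH_0$ with Poincaré pairing $\langle e,b\rangle=1$ and $c(b,\bar H)\le-c(e,H)$.

The point class is invertible, so $e*QH_0$ is one-dimensional. Hence $\langle e,b\rangle=1$ determines $e*b$, and $e=b*b_1$ for a class $b_1$ independent of $H$. The triangle inequality gives $c(e,\bar H)\le c(b,\bar H)+c(b_1,0)$, which proves (7).

These properties are the inputs to the arguments of [EP1, EP2]. It follows that the homogenization $\bar c_e$ of $c(e,\cdot)$ on mean-zero Hamiltonians is, up to the usual constant factor, a Calabi quasimorphism. It descends to $\mathrm{Ham}(X)$, whose fundamental group is finite [G]. It also follows that $\zeta_e(H)=\lim_k c(e,kH)/k$ is a symplectic quasi-state. In particular, $\zeta_e(-H)=-\zeta_e(H)$.

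### The estimate on $L$

**Lemma 6.1.** *There is a constant $C$ such that $c([X],H)\ge\int_0^1\min_LH_t\,dt-C$ for all $H$.*

*Proof.* We use Albers' half-cylinder map [A], with a correction term. By (3), $\Gamma=\partial D$ for a smooth $2$-chain $D$ in $L$ with coefficients in $\mathbb Q_p$. This chain is independent of $H$.

We may assume that $H$ is non-degenerate. For a capped orbit $x$, let $\mathcal H(x;k,m)$ be the space of Floer half-cylinders $f:(-\infty,0]\times S^1\to X$ such that:

- $f$ is asymptotic to $x$;
- the boundary of $f$ lies on $L$ and has class $m$;
- $f$, together with the capping, has Maslov index $k$.

We use tame almost complex structures equal to $J$ near the boundary, and a small generic Hamiltonian perturbation in the interior. The space has dimension $|x|-2+k$. We may assume that $\mathrm{ev}(f)=f(0,0)$ is transverse to $q$, $\Gamma$ and $D$.

If the space is non-empty, positivity of energy and (1), (2) give
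$$\nu(y^m)\ge\int_0^1\min_LH_t\,dt-\mathcal A_H(x)-k/2-1,\tag{8}$$
where the last term allows for the perturbation. For $|x|=4$ define
$$\Psi(x)=\sum_my^m\Big(\mathrm{ev}_*\mathcal H(x;0,m)\cdot q+\kappa'\,\mathrm{ev}_*\mathcal H(x;-2,m)\cdot D\Big),$$
where the sign $\kappa'$ is chosen below. This series and those below converge as in (4).

Let $\mathcal N^3_m$ and $\mathcal N^1_m$ be the spaces of Maslov index $0$ and $-2$ in either of the two problems described below. They have dimensions $3$ and $1$. Write $\partial_0$ for the codimension-one boundary that comes from Floer breaking or from the end of the parameter interval.

We count the ends of $\mathrm{ev}^{-1}(q)\subset\mathcal N_m^3$ as in Step 3 of §3. Breaking and disc bubbling cannot occur together, because rigid solutions do not evaluate into $\Gamma$. We obtain
$$\sum_my^m\,\mathrm{ev}_*(\partial_0\mathcal N_m^3)\cdot q=\pm\sum_my^m\,\mathrm{ev}_*(\mathcal N_m^1)\cdot\Gamma .$$
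No bubbling occurs in $\mathcal N^1_m$, and $\Gamma=\partial D$. So for a universal sign $\kappa'$,
$$\sum_my^m\Big(\mathrm{ev}_*(\partial_0\mathcal N^3_m)\cdot q+\kappa'\,\mathrm{ev}_*(\partial_0\mathcal N^1_m)\cdot D\Big)=0.\tag{9}$$

The first problem is that of half-cylinders asymptotic to an orbit of degree $5$. Here (9) says that $\Psi\circ\partial=0$.

The second problem is that of discs with a cylindrical neck of length $R\ge0$ carrying the Hamiltonian term, with the unperturbed equation at $R=0$. The end $R=\infty$ contributes $\Psi(\mathrm{PSS}[X])$. At $R=0$, by (a), only the constant disc at $q$ contributes. So (9) says that $\Psi(\mathrm{PSS}[X])=\pm1$.

Every cycle $\sum a_xx$ representing $\mathrm{PSS}[X]$ therefore has a term with $\nu(a_x)+\nu(\Psi(x))\le0$. By (8), this term satisfies
$$\mathcal A_H(x)-\nu(a_x)\ge\int_0^1\min_LH_t\,dt-C,$$
where $C$ depends only on the valuations of the coefficients of $D$. ∎

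### Proof of Theorem A(3)

The unit is the sum of the idempotents $e$, so $c([X],H)\le\max_ec(e,H)$. Lemma 6.1 then gives $\max_e\zeta_e(H)\ge\min_LH$ for all $H$.

A single $e$ works for all $H$. Otherwise there are functions $H_\pm$ with $\zeta_{e_\pm}(H_\pm)<0=\min_LH_\pm$. By monotonicity, a smooth approximation to $\min(H_+,H_-)$ would violate the inequality just proved.

Applying the inequality for this $e$ to $H$ and to $-H$ gives $\min_LH\le\zeta_e(H)\le\max_LH$. ∎

### Proof of Corollary C

Let $\Delta$ be the triangle of $\mathbb P(1,1,4)$ and let $v$ be its singular vertex. After rescaling the form, the torus $T_a$ of [TV] is $T_\Delta(tv)$ with $a=(1-t)/3$. So the conjecture is a case of Theorem A(1). It also follows directly from Theorem D and the critical point $(1/4,2)$ given in §1.

All other fibres of the standard moment map are displaceable, so the Clifford torus is superheavy for each of our quasi-states [EP2, EP3]. Superheaviness is Hamiltonian invariant, and two sets that are superheavy for the same quasi-state intersect. Hence $T_a$ cannot be displaced from the Clifford torus.

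Let $\bar c_t$ be the quasimorphism attached to $T_\Delta(tv)$. Regard $H\in C_c^\infty(\operatorname{Int}\Delta)$ as a function on $X$, with time-one map $\phi_H$. Then
$$\bar c_t(\phi_H)=H(tv)-\operatorname{mean}(H).$$
Finitely many values $H(tv)$ and the mean can be prescribed independently. So the $\bar c_t$ are linearly independent.

Finally, choose a linear function $g$ with $g(v)=1$. On $\operatorname{Int}\Delta\cap\{0<g<1\}$ choose a cutoff $0\le\chi\le1$ that equals $1$ on the segment $(0,v)$ and whose support is mapped properly to $(0,1)$ by $g$. For $h\in C_c^\infty(0,1)$ put $H_h=\chi\cdot(h\circ g)$.

The map $h\mapsto\phi_{H_h}$ is a homomorphism, and $\phi_{H_h}$ has Hofer norm at most $\max h-\min h$. Conversely, $|\bar c_t-\bar c_{t'}|$ is bounded by the Hofer norm, and it takes the value $|h(t)-h(t')|$ on $\phi_{H_h}$. So the norm equals $\max h-\min h$. ∎
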